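\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{lemB}{Lemma B}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\dd}{\mathfrak{d}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{The maximal Fourier transform of a convex body in $\R^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a convex body $K\subset\R^d$, let $\M_K(\omega)=\sup_{\lambda>0}\lambda^{(d+1)/2}|\widehat\chi_K(\lambda\omega)|$. We show that $\M_K\in L^{2,\infty}(S^{d-1})$, with norm at most $C_d|\partial K|^{1/2}$, assuming neither smoothness nor curvature. This estimate is sharp, and was known for $d=2$. Its proof uses the Nikodym maximal inequality, a consequence of the recent local smoothing theorem. The $L^q$ bounds for $q<2$ are proved without that input. We give an application to lattice points in rotated convex bodies.
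\end{abstract}
\maketitle

\section{Introduction}
Let $K\subset\R^d$ be a convex body, that is, a compact convex set with nonempty interior. Write $\widehat u(\xi)=\int u(z)e^{-iz\cdot\xi}\,dz$, and define
\[
\M_K(\omega)=\sup_{\lambda>0}\lambda^{\frac{d+1}2}|\widehat\chi_K(\lambda\omega)|,\qquad\omega\in S^{d-1}.
\]
If $\partial K$ is smooth with positive curvature, then $\M_K$ is bounded, by the work of Hlawka \cite{hl} and Herz \cite{he}. When the curvature vanishes this fails, and one asks how integrable $\M_K$ is. Randol showed in \cite{ra} that $\M_K\in L^q(S^{d-1})$ for some $q>2$ if $\partial K$ is analytic. Svensson \cite{sv} extended this to smooth boundaries of finite type.

Less can be true for rough bodies. If $K$ is a cube and $\omega$ makes a small angle $\vartheta$ with the normal to a face, then taking $\lambda\approx\vartheta^{-1}$ in the product formula for $\widehat\chi_K$ gives $\M_K(\omega)\gtrsim\vartheta^{-(d-1)/2}$. Thus $\M_K\notin L^2$, and the most one can expect in general is
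\begin{equation}\label{question}
\M_K\in L^{2,\infty}(S^{d-1}).
\end{equation}
For $d=2$, (\ref{question}) was proved by Brandolini, Colzani, Iosevich, Podkorytov and Travaglini \cite{bcipt}. In the plane, $\widehat\chi_K$ is controlled pointwise by lengths of chords, because the parallel section function is concave. This concavity is lost when $d\ge3$.

For a \emph{fixed} $\lambda$, the bound $\|\widehat\chi_K(\lambda\,\cdot)\|_{L^2(S^{d-1})}\lesssim\lambda^{-(d+1)/2}$ holds for all convex bodies. This is a theorem of Brandolini, Hofmann and Iosevich \cite{bhi}, who extended results of Podkorytov \cite{po} and Varchenko \cite{va}; see \cite{imm} for recent work on such averages. With the supremum inside the norm and $d\ge3$, we know of no $L^q$ estimate in the literature that does not assume smoothness. We prove (\ref{question}) in all dimensions, with a uniform constant.

\begin{theorem}\label{weak}
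Let $d\ge3$. For every convex body $K\subset\R^d$ and every $\alpha>0$,
\[
|\{\omega\in S^{d-1}:\M_K(\omega)>\alpha\}|\le C_d\,|\partial K|\,\alpha^{-2}.
\]
\end{theorem}

At one point the proof uses the following result. Let $\mathcal N_\delta f(x)$ be the supremum of the averages of $|f|$ over the $\delta$-neighborhoods of unit segments centered at $x$.

\begin{thmA}[The Nikodym maximal inequality]
For $k\ge2$, $\epsilon>0$ and $0<\delta<1$, we have $\|\mathcal N_\delta f\|_{L^k(\R^k)}\le C_{k,\epsilon}\delta^{-\epsilon}\|f\|_{L^k(\R^k)}$.
\end{thmA}

The case $k=2$ is due to C\'ordoba \cite{co}. In general, Theorem A follows from the Bochner--Riesz conjecture (see \cite{tao}), which follows from Sogge's local smoothing conjecture \cite{so}. The latter is the bound $\|e^{it\sqrt{-\Delta}}f\|_{L^p(\R^k\times[1,2])}\lesssim_\epsilon\|f\|_{W^{\epsilon,p}}$ for $p=2k/(k-1)$, and it is proved for all $k$ in the preprint \cite[Theorem 1.1]{oai}. For $d\ge4$, Theorem \ref{weak} rests on that preprint. For $d=3$ classical estimates suffice (Remark \ref{three}). Away from the endpoint, no such input is needed.

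\begin{theorem}\label{strong}
Let $d\ge3$ and $0<q<2$. For every convex body $K\subset\R^d$,
\[
\|\M_K\|_{L^q(S^{d-1})}\le C_{d,q}|\partial K|^{1/2}.
\]
\end{theorem}

Randol introduced $\M_K$ in order to count lattice points. For $\theta\in SO(d)$, set
\[
\mathcal E(R,\theta,x)=\#\big(\mathbb Z^d\cap(R\theta K+x)\big)-R^d|K|.
\]

\begin{corollary}\label{lattice}
For every convex body $K\subset\R^d$, $d\ge3$, the function
\[
\theta\mapsto\sup_{R\ge1}\sup_{x\in\R^d}R^{-(d-2+\frac2{d+1})}|\mathcal E(R,\theta,x)|
\]
belongs to $L^{d+1,\infty}(SO(d))$.
\end{corollary}

For almost every rotation, this exponent was obtained up to a logarithm in \cite{iss} for smooth bodies of finite type, and in \cite{bcipt} for all planar convex bodies. Guo \cite{guo} obtained a slightly smaller exponent for smooth bodies of finite type. The proof below shows that the supremum is finite almost everywhere using only Theorem \ref{strong}.

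\begin{proof}[Proof that Theorem \ref{weak} implies Corollary \ref{lattice}]
Here constants may depend on $K$, and measures are normalized. Let $A_jg(\theta)$ be the mean of $g(\theta^{-1}m/|m|)$ over $m\in\mathbb Z^d$ with $0<|m|\le2^j$. Put $\mathcal A=1+\sup_{j\ge0}A_j\M_K$. Smoothing at scale $\epsilon$ and Poisson summation give
\[
|\mathcal E|\lesssim R^{d-1}\epsilon+\mathcal A(\theta)(R/\epsilon)^{\frac{d-1}2}
\]
for small $\epsilon$. For $\epsilon\gtrsim1$ this follows from the trivial bound $|\mathcal E|\lesssim R^{d-1}$. Optimizing in $\epsilon$, we see that it suffices to show $\mathcal A\in L^{2,\infty}$.

Let $g=\sum g_k$ be the expansion in spherical harmonics, and let $P_k$ be the zonal polynomial of degree $k$ with $P_k(1)=1$. By Schur orthogonality,
\[
\|A_jg-g_0\|_2^2=\sum_{k\ge1}\|g_k\|_2^2\ \operatorname*{mean}_{m,m'}P_k\Big(\frac{m\cdot m'}{|m||m'|}\Big).
\]
If $k\le2^{j/2}$, comparing the sum over $m$ with its integral, which vanishes, bounds the mean by $O(k2^{-j})$. If $k>2^{j/2}$, we use $|P_k(\cos\vartheta)|\lesssim(k\sin\vartheta)^{-1/2}$. Only a fraction $O(2^{-j/4})$ of the pairs have $\sin\vartheta\le2^{-j/4}$, so the mean is $O(2^{-j/8})$. Interpolation with the trivial $L^1$ and $L^\infty$ bounds shows that $g\mapsto\sup_j|A_jg|$ is bounded on $L^p$ for $1<p<\infty$. Hence it is bounded on $L^{2,\infty}$.
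\end{proof}

Our method comes from Cladek's treatment of wave multipliers for planar convex domains \cite{cl}, which builds on \cite{sz}. There, estimates are expressed in terms of caps. At each frequency the boundary is replaced by an approximation that permits repeated integration by parts, and the error is controlled by the total mass of the second derivative. We use this scheme twice, in Sections \ref{single} and \ref{regular}. Two further arguments are needed for $\M_K$. The error estimate has no room to spare along the edges of $K$, and there we study the lines swept out by the normals. To pass from one scale to all scales, we use an affine invariant stopping time argument, in the spirit of the corona decompositions of \cite{ds}.

\subsection*{Notation}
We put $n=d-1$, and $\omega$ denotes a unit vector. From now on, implied constants may depend on $d$, $q$ and other fixed parameters, but never on $K$. The letter $c$ denotes a positive constant that may change. A dyadic number is an integer power of $2$. A quantity is \emph{negligible} if it is $O(N^{-M})$ for every $M$.

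\section{Preliminaries on convex bodies in $\R^d$}
We call $K$ \emph{normalized} if $B(0,1)\subset K\subset B(0,d)$. By John's theorem, every convex body is an affine image of a normalized one. Let $h_K$ be the support function, and define
\begin{gather*}
H_\xi(z)=h_K(\xi)-z\cdot\xi,\qquad K_\xi=\{z\in K:H_\xi(z)\le1\},\\
K(\omega,t)=K_{\omega/t},\qquad D(\omega,t)=t^{-d-1}|K(\omega,t)|^2.
\end{gather*}
Thus $K(\omega,t)$ is the cap of depth $t$ in the direction $\omega$. If $z_0\in K$ and $H_\omega(z_0)=0$, then for $s\ge1$,
\begin{equation}\label{double}
K(\omega,t)\subset K(\omega,st)\subset z_0+s(K(\omega,t)-z_0).
\end{equation}
In the rest of this section $K$ is normalized.

\subsection*{Covering by caps}
Define the norm $\|\eta\|_\xi=\sup\{\eta\cdot(z-z'):z,z'\in K_\xi\}$. By (\ref{double}), $\|\cdot\|_{s\xi}\le\|\cdot\|_\xi\le s\|\cdot\|_{s\xi}$ for $s\ge1$. For $\xi=\omega/t$, let $U(\omega,t)$ be the set of directions of the vectors $\xi'$ with $\|\xi'-\xi\|_\xi\le c_1:=1/(8d)$. This set increases with $t$.

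\begin{lemma}\label{slow}
Let $0<t\le1$ and $\xi=\omega/t$.
\begin{enumerate}
\item $|\eta|\le d|\xi|\,\|\eta\|_\xi$.
\item If $\|\xi'-\xi\|_\xi\le1/4$, then $K_{2\xi}\subset K_{\xi'}\subset K_{\xi/2}$.
\item If $\omega'\in U(\omega,t)$, there is $t'\in[t/4,t]$ with
$K(\omega,t/4)\subset K(\omega',t')\subset K(\omega,t)$. In particular $D(\omega',t')\approx D(\omega,t)$.
\end{enumerate}
\end{lemma}
\begin{proof}
By (\ref{double}), $K_\xi$ contains a ball of radius $t/(2d)$, which gives (1). For (2), let $H_\xi(z_0)=0$. Convexity gives $|(\xi'-\xi)\cdot(z-z_0)|\le\frac14\max(1,H_\xi(z))$ on $K$. Hence $0\le H_{\xi'}(z_0)\le\frac14$ and
\[
H_\xi-\tfrac14\max(1,H_\xi)\le H_{\xi'}\le H_\xi+\tfrac14+\tfrac14\max(1,H_\xi).
\]
This gives (2). For (3), apply (1) and (2) to $2\xi$ and $2\xi'$.
\end{proof}

\begin{lemma}\label{vitali}
Let $\mathcal P$ be a set of pairs $(\omega,t)$ with $t\le1$ dyadic. There are $(\omega_i,t_i)\in\mathcal P$ and disjoint sets $U_i'\subset U(\omega_i,t_i)$ such that
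\[
t_i^{n/2}\lesssim D(\omega_i,t_i)^{1/2}|U_i'|,
\]
and such that each $(\omega,t)\in\mathcal P$ satisfies $\omega\in U(\omega_i,t_i)$ and $t\le t_i$ for some $i$.
\end{lemma}
\begin{proof}
Go through the dyadic $t$ in decreasing order. Select pairs one at a time, as long as their direction lies outside all the sets $U(\omega_i,t_i)$ already chosen. Put $\xi_i=\omega_i/t_i$, and define $U_i'$ like $U(\omega_i,t_i)$, with $c'=c_1/9$ in place of $c_1$. The set $\{\xi':\|\xi'-\xi_i\|_{\xi_i}\le c'\}$ has volume $\approx|K_{\xi_i}|^{-1}$ and lies in $B(0,2/t_i)$. Thus $|U_i'|\gtrsim t_i^d/|K_{\xi_i}|$, which is the stated bound.

Suppose $j$ is selected after $i$, and $\|a\omega-\xi_i\|_{\xi_i}\le c'$, $\|b\omega-\xi_j\|_{\xi_j}\le c'$ with $a,b>0$. Then $a\le2b$, so $\frac ab\|\cdot\|_{a\omega}\le2\|\cdot\|_{b\omega}$. By Lemma \ref{slow}(2), $\|\frac ab\xi_j-a\omega\|_{\xi_i}\le8c'$. This gives $\omega_j\in U(\omega_i,t_i)$, a contradiction. So the $U_i'$ are disjoint, and each stage ends after finitely many steps.
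\end{proof}

For a relatively open set $Y\subset\partial K$, define
\[
G_Y(\omega)=\sup\{D(\omega,t):0<t\le1/2,\ K(\omega,t)\cap\partial K\subset Y\},\qquad G=G_{\partial K},
\]
with $\sup\emptyset=0$.

\begin{lemma}\label{G}
We have $|\{G_Y>\alpha\}|\lesssim|Y|/\alpha$. Consequently $\int_EG_Y^{1/2}\lesssim(|E||Y|)^{1/2}$ for $E\subset S^{d-1}$.
\end{lemma}
\begin{proof}
Let $B$ be the unit ball. For each cap in the definition of $G_Y$ with $D>\alpha$, choose an ellipsoid with $a+TB\subset K(\omega,t)\subset a+dTB$. Let $\Sigma$ be the radial projection of $a+\frac12TB$ onto $\partial K$. Every point of the cap is $sz^*$ with $z^*\in K(\omega,t)\cap\partial K$ and $1-t\le s\le1$. Hence $\Sigma\subset Y$ and $|\Sigma|\gtrsim|K(\omega,t)|/t$.

Select greedily a disjoint family $\{\Sigma_i\}$ such that each $\Sigma$ meets some $\Sigma_i$ with $t\le2t_i$. In that situation there is $z\in a_i+\frac12T_iB$ with $H_\omega(z)\lesssim t_i$. Since $z+\frac12T_iB\subset K$, we get $|T_i^*\omega|\lesssim t_i$. The set of all such $\omega$ has measure
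\[
\lesssim\frac{t_i^d}{|\det T_i|}\approx\frac{|K(\omega_i,t_i)|}{t_iD(\omega_i,t_i)}\lesssim\frac{|\Sigma_i|}\alpha.
\]
Now sum in $i$.
\end{proof}

\subsection*{Points of bounded curvature}
Let $F_L$ be the closed set of points of $\partial K$ that lie in a closed ball of radius $1/L$ contained in $K$. Let $E_L$ be the set of $\omega$ such that $\diam K(\omega,t)>L\sqrt t$ for some $t>0$. The next lemma is of a known type; compare \cite{sw}.

\begin{lemma}\label{rolling}
For $L\ge1$, $|\partial K\setminus F_L|\lesssim L^{-1}$ and $|E_L|\lesssim L^{-2}$.
\end{lemma}
\begin{proof}
Let $f$ be $h_K$ or the Minkowski functional of $K$. The positive measure $\Delta f$ has mass $\lesssim1$ on $B(0,4)$. Suppose $\frac12\le|x|\le1$, $f$ is differentiable at $x$, and the Hardy--Littlewood maximal function of this measure is at most $A\ge1$ at $x$. The nonnegative convex function $f(x+v)-f(x)-\nabla f(x)\cdot v$ then has mean $O(Ar^2)$ on $|v|=r$, for $r\le2$. Since $f$ is Lipschitz, it follows that
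\[
f(x+v)\le f(x)+\nabla f(x)\cdot v+CA|v|^2\quad\text{for all }v.
\]
By homogeneity the same holds at $sx$ for $s\ge1$. So it holds for all $|x|\ge1$ outside a set of directions of measure $O(1/A)$.

For the Minkowski functional and $x\in\partial K$, this inequality puts a ball of radius $\gtrsim1/A$ through $x$ inside $K$. For $h_K$ and $x=\omega$, it gives $(z-\nabla h_K(\omega))\cdot v\le t+CA|v|^2$ for $z\in K(\omega,t)$. Hence $\diam K(\omega,t)\lesssim\sqrt{At}$.
\end{proof}

For any convex body $\mathcal K$ and $z\in\mathcal K$, define the Macbeath regions $M(z,s)=z+s\big((\mathcal K-z)\cap(z-\mathcal K)\big)$.

\begin{lemB}[Ewald, Larman and Rogers, \cite{elr}]
If $M(z,\frac12)$ meets $M(z',\frac12)$, then $M(z',1)\subset M(z,5)$.
\end{lemB}

\subsection*{Graphs and their mollifications}
Let $z_0\in\partial K$, and let $e_d$ be a unit vector within $1/(4d)$ of $-z_0/|z_0|$. Take orthogonal coordinates $z=(x,y)\in\R^n\times\R$ centered at $z_0$, with the $y$-axis along $e_d$. In a ball of radius $\approx1$ about $z_0$, $K$ coincides with the epigraph of a convex function $\phi$ on $\R^n$ with Lipschitz constant $\lesssim1$. We call this a \emph{chart}. The Hessian $\nabla^2\phi$ is a measure, of mass $O(r^{n-1})$ on each ball of radius $r$.

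Let $\varrho\in C_c^\infty(B(0,1))$ be even with integral $1$, and write $f_s=f*s^{-n}\varrho(\cdot/s)$. Let $f$ be a difference of convex functions and $W\ge0$. Taylor's formula for $f(x+v)+f(x-v)-2f(x)$ gives
\begin{equation}\label{moll}
\int W|f-f_s|\,dx\lesssim s^2\int\sup_{|x-x'|\le s}W(x)\,d|\nabla^2f|(x').
\end{equation}

\section{Reduction to two estimates for caps}\label{reduction}
In this section we deduce Theorems \ref{weak} and \ref{strong} from Propositions \ref{oneprop} and \ref{regprop}. Fix $1<q\le2$. Theorem A will be used only when $q=2$, and only in the proof of the first proposition.

\begin{proposition}\label{oneprop}
Let $K$ be normalized, $\kappa>0$, and let $\mathcal B$ be a bounded subset of $C_c^\infty(\R)$. For $N\ge1$, set
\[
W_N(\omega)=\sup N^{\frac{d+1}2}\Big|\int_Ke^{-i\lambda z\cdot\omega}\Psi(z\cdot\omega)\,dz\Big|.
\]
The supremum is over $N\le\lambda\le2N$ and over $\Psi\in\mathcal B$ supported in $[-h_K(-\omega)+\kappa,\,h_K(\omega)-\kappa]$. Then $\|W_N\|_q\lesssim N^{-c}$, where $c=c(d,q)>0$.
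\end{proposition}

Let $\psi_0$ be smooth and real, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Put $\psi(s)=\psi_0(s)-\psi_0(2s)$. For dyadic $N\ge2$, define
\begin{gather*}
v_N(\omega,t)=\sup_{t/2\le t'\le t}\Big(\frac N{t'}\Big)^{\frac{d+1}2}\Big|\int_Ke^{iNH_\omega(z)/t'}\psi(H_\omega(z)/t')\,dz\Big|,\\
X_N=v_N^q\,D^{\frac{1-q}2},\qquad
\mathcal C_N=\sup_{K\text{ normalized}}\int_{S^{d-1}}\sup_{0<t\le1/4}X_N(\omega,t)\,d\omega.
\end{gather*}
By (\ref{double}),
\begin{equation}\label{trivial}
v_N\lesssim N^{\frac{d+1}2}D^{1/2},
\end{equation}
so $\mathcal C_N<\infty$ by Lemma \ref{G}. Restricting $t$ to dyadic values changes the supremum only by a bounded factor. Since $D\approx1$ for $\kappa\le t\le1/4$, Proposition \ref{oneprop} gives
\begin{equation}\label{top}
\int\sup_{\kappa\le t\le1/4}X_N(\omega,t)\,d\omega\lesssim_\kappa N^{-c}.
\end{equation}

\subsection*{Rescaling}
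Let $K=T\tilde K+a$, $\beta=|T^*\omega|$ and $\tilde\omega=T^*\omega/\beta$. The values of $v_N$, $D^{1/2}$ and $X_N$ for $K$ at $(\omega,t)$ are $|\det T|\beta^{-(d+1)/2}$ times their values for $\tilde K$ at $(\tilde\omega,t/\beta)$. Also
\begin{equation}\label{jac}
d\omega=|\det T|^{-1}\beta^d\,d\tilde\omega.
\end{equation}
Put $\Lambda=32d$, and fix a dyadic $t_*\le1/(2\Lambda)$.

\begin{lemma}\label{rescale}
If $K$ is normalized, $t_0\le t_*$ and $U=U(\omega_0,t_0)$, then
\[
\int_U\sup_{t\le t_0}X_N(\omega,t)\,d\omega\lesssim\mathcal C_Nt_0^{n/2},\qquad\int_UX_N(\omega,t_0)\,d\omega\lesssim N^{-c}t_0^{n/2}.
\]
\end{lemma}
\begin{proof}
Write $K'=K(\omega_0,\Lambda t_0)=T\tilde K+a$ with $\tilde K$ normalized. Let $\omega\in U\subset U(\omega_0,\Lambda t_0)$. By Lemma \ref{slow}(3) and (\ref{double}), $K(\omega,2t_0)\subset K'$, and the width of $K'$ in the direction $\omega$ lies between $\Lambda t_0/4$ and $4\Lambda t_0$. Hence $4t_0\le\beta\le2\Lambda t_0$. For $t\le t_0$, the quantity $X_N(\omega,t)$ is the same for $K$ and $K'$. Passing to $\tilde K$ and using (\ref{jac}) produces the factor $\beta^{n/2}\approx t_0^{n/2}$. Now use the definition of $\mathcal C_N$ for the first bound and (\ref{top}) for the second.
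\end{proof}

\subsection*{The stopping time argument}
Call a pair $(\omega,t)$, with $t\le t_*$ dyadic, \emph{$L$-regular} if
\[
K(\omega,t)\cap F_L\ne\emptyset\qquad\text{and}\qquad\diam K(\omega,t)\le L\sqrt t.
\]

\begin{proposition}\label{regprop}
If $K$ is normalized and $L\ge1$, then
\[
\int\sup\{X_N(\omega,t):(\omega,t)\text{ is $L$-regular}\}\,d\omega\le C_LN^{-c}.
\]
\end{proposition}

\begin{proof}[Proof that Propositions \ref{oneprop} and \ref{regprop} imply Theorems \ref{weak} and \ref{strong}]
First let $K$ be normalized. For any set $\mathcal P$ of pairs with $t\le t_*$ dyadic, Lemmas \ref{vitali} and \ref{rescale} give
\begin{equation}\label{restart}
\int\sup_{t:(\omega,t)\in\mathcal P}X_N(\omega,t)\,d\omega\lesssim\mathcal C_N\sum_iD(\omega_i,t_i)^{1/2}|U_i'|.
\end{equation}
By Lemma \ref{slow}(3), $G\gtrsim D(\omega_i,t_i)$ on $U_i'$.

Take for $\mathcal P$ the pairs that are not $L$-regular, and let $Y=\partial K\setminus F_L$. By the same lemma and (\ref{double}), for each $i$ either $G_Y\gtrsim D(\omega_i,t_i)$ on $U_i'$, or $U_i'\subset E_{L/4}$. By Lemmas \ref{G} and \ref{rolling}, the sum in (\ref{restart}) is
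\[
\lesssim\int G_Y^{1/2}+\int_{E_{L/4}}G^{1/2}\lesssim L^{-1/2}.
\]
Together with (\ref{top}) and Proposition \ref{regprop}, this yields
\[
\mathcal C_N\le C_LN^{-c}+CL^{-1/2}\mathcal C_N,
\]
with $C$ independent of $L$. Fixing $L$ large, we obtain $\mathcal C_N\lesssim N^{-c}$.

Next take $\mathcal P=\{D\ge D_0\}$. If $D_0$ is large, this condition forces $t\le t_*$, and the sum in (\ref{restart}) is $\lesssim\int_{G\gtrsim D_0}G^{1/2}\lesssim D_0^{-1/2}$. For the remaining $D_0$ we use the bound on $\mathcal C_N$. Thus, with $t\le1/4$ dyadic,
\begin{equation}\label{level}
\int\sup_{t:\,D_0\le D(\omega,t)<2D_0}v_N(\omega,t)^q\,d\omega\lesssim N^{-c}D_0^{\frac{q-1}2}\min(1,D_0^{-1/2}).
\end{equation}
Let $V_N(\omega)$ be the supremum of $v_N(\omega,t)$ over dyadic $t\le1/4$. If $q<2$, we sum (\ref{level}) over dyadic $D_0$ and get $\|V_N\|_q^q\lesssim N^{-c}$.

If $q=2$, the right side of (\ref{level}) is at most $N^{-c}$. By (\ref{trivial}), $v_N>\alpha$ requires $D\gtrsim\alpha^2N^{-d-1}$. The set $\{G>\alpha^2N\}$ has measure $\lesssim\alpha^{-2}N^{-1}$. Outside it only $O(\log N)$ dyadic values of $D_0$ matter, so
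\[
|\{V_N>\alpha\}|\lesssim\alpha^{-2}(N^{-1}+N^{-c}\log N).
\]

Given $\lambda\ge4$, let $N_0$ be the largest dyadic number with $N_0\le\lambda/4$. We have
\[
\psi_0(\lambda H_{\pm\omega}/N_0)=\psi_0(\lambda H_{\pm\omega})+\sum_{2\le N\le N_0}\psi(\lambda H_{\pm\omega}/N).
\]
On $K$, the function $1-\psi_0(\lambda H_\omega/N_0)-\psi_0(\lambda H_{-\omega}/N_0)$ is a cutoff of the kind in Proposition \ref{oneprop}, with $\kappa=1/8$. Therefore
\[
\M_K(\omega)\lesssim1+\sum_NW_N(\omega)+\sum_\pm\Big(G(\pm\omega)^{1/2}+\sum_NV_N(\pm\omega)\Big).
\]
Since $L^{2,\infty}$ is normable, both theorems follow for normalized bodies.

In general write $K=T\tilde K+a$ with $\tilde K$ normalized, and let $\beta_0$ be the least singular value of $T$. Then $|\partial K|\approx|\det T|/\beta_0$ and
\[
\M_K(\omega)=|\det T|\beta^{-(d+1)/2}\M_{\tilde K}(\tilde\omega).
\]
By (\ref{jac}), the part of $\{\M_K>\alpha\}$ where $\beta\approx2^j\beta_0$ has measure $\lesssim2^{-j}|\partial K|\alpha^{-2}$. Summing over $j\ge0$ proves Theorem \ref{weak}. For $\frac{2d}{d+1}\le q<2$, (\ref{jac}) and $\beta_0^d\le|\det T|$ give
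\[
\|\M_K\|_q^q\lesssim|\det T|^{q-1}\beta_0^{d-q(d+1)/2}\le(|\det T|/\beta_0)^{q/2}.
\]
Smaller $q$ follow from H\"older's inequality.
\end{proof}

\section{The estimate at a single scale}\label{single}
This section contains the proof of Proposition \ref{oneprop}. We may assume that $N$ is large.

\subsection*{Two lemmas}
Let $u\in L^1(\R^d)$ be supported in a fixed ball, and let $p$ range over a fixed ball of $\R^n$. Define
\[
u^*(p)=\sup N^{\frac{d+1}2}\Big|\int u(z)e^{-i\tau z\cdot(p,-1)}\Psi(z\cdot(p,-1))\,dz\Big|.
\]
The supremum is over a fixed range $\tau\approx N$ and a fixed bounded set of $\Psi\in C_c^\infty(\R)$.

\begin{lemma}\label{sobolev}
Let $N^{-1/2}\le\delta\le1$. If $z\cdot(p,-1)$ varies by $O(\delta)$ on $\supp u$, then for every $M$, with a slightly larger range of $\tau$,
\begin{equation}\label{sob1}
u^*(p)^2\lesssim\delta N^{d+1}\int_{\tau\approx N}|\widehat u(\tau p,-\tau)|^2\,d\tau+N^{-M}\|u\|_1^2.
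\end{equation}
Moreover, for any $u$ as above,
\begin{equation}\label{sob2}
\int u^*(p)^2\,dp\lesssim N^3\int\Big(\int|u(x,y)|\,dy\Big)^2dx.
\end{equation}
\end{lemma}
\begin{proof}
We may multiply $\Psi$ by a bump function of width $\approx\delta$, so that $|\widehat\Psi(\sigma)|\lesssim_M\delta(1+\delta|\sigma|)^{-M}$. The integral defining $u^*$ equals $\frac1{2\pi}\int\widehat u((\tau-\sigma)(p,-1))\widehat\Psi(\sigma)\,d\sigma$, and Cauchy--Schwarz gives (\ref{sob1}). For (\ref{sob2}), take $\delta=1$, integrate in $p$, and apply Plancherel's theorem in $x$ for each $\tau$.
\end{proof}

\begin{lemma}\label{nonstat}
Let $N^{-1+\epsilon}\le s\le1$, and let $a$ be supported in a fixed ball. Suppose $|\partial^\alpha a|\lesssim s^{-|\alpha|}$ for all $\alpha$, and $|\partial^\alpha f|\lesssim s^{1-|\alpha|}$ for $\alpha\ne0$. Suppose also that $|\nabla f(x)-p|\gtrsim1$ whenever $(x,f(x))\in\supp a$. Then for $\tau\approx N$, the integral $\int_{y\ge f(x)}a(x,y)e^{i\tau(y-p\cdot x)}\,dx\,dy$ is negligible.
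\end{lemma}
\begin{proof}
Integrate by parts repeatedly in $y$, and then in $x$ in each boundary term. Every step gains a factor $(Ns)^{-1}$.
\end{proof}

\subsection*{Localization}
Let $\kappa_1$ be small in terms of $\kappa$ and $d$. We restrict $\omega$ to a ball of radius $\kappa_1$ about some $\omega_0$. By a partition of unity, we replace $\chi_K$ by $u=b\chi_K$, with $b$ smooth and supported in a ball of radius $\kappa_1$. If this ball misses $\partial K$, the integral is negligible. So suppose it contains $z_0\in\partial K$. We may assume $H_{\pm\omega_0}(z_0)\ge\kappa/2$, since otherwise the integrand vanishes.

Choose a chart at $z_0$ with $|e_d\cdot\omega_0|\gtrsim1$. Replacing $\omega$ by $-\omega$ if necessary, we can write $\omega=(p,-1)/|(p,-1)|$, with $p$ in a ball $P$ of radius $O(\kappa_1)$. It suffices to show that $\|u^*\|_{L^q(P)}\lesssim N^{-c}$.

Let $z_1\in K$ satisfy $H_{\omega_0}(z_1)=0$, and put $w=z_1-z_0$. Then $w\cdot(p,-1)\ge\kappa/3$ on $2P$. On the other hand, $w\cdot(\zeta,-1)\le C\kappa_1$ for every subgradient $\zeta$ of $\phi$ at a point $|x|\le4\kappa_1$. Hence there is a unit vector $e\in\R^n$ with
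\begin{equation}\label{nonnormal}
e\cdot(p-\zeta)\gtrsim1\qquad\text{for all }p\in2P\text{ and all such }\zeta.
\end{equation}

\subsection*{Approximating the boundary}
Let $\epsilon>0$ be small, depending on $d$ and $q$. Set
\[
\delta=N^{-1/20},\qquad\nu=N^\epsilon,\qquad r=\frac\nu{N\delta},\qquad s=\frac{\nu^{1/4}}N.
\]
Tile $\R^d$ by cubes $Q$ of side $r$, and take a smooth partition of unity $\{\beta_Q\}$ adapted to the cubes $2Q$. If $2Q$ misses the graph of $\phi$, then $(\beta_Qu)^*$ is negligible. We discard those cubes, and those with $\beta_Qb=0$.

Let $Q'\subset\R^n$ be the projection of $2Q$, with center $x_Q$. Let $Q^*$ be a closed ball of radius $Cr$ about $x_Q$ containing the $r$-neighborhood of $Q'$. These balls have bounded overlap. Let $\Gamma_Q$ be the set of subgradients of $\phi$ at points of $Q^*$. For $x\in Q^*$ and $\zeta$ in the convex hull of $\Gamma_Q$,
\begin{equation}\label{subgrad}
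\phi(x')\ge\phi(x)+\zeta\cdot(x'-x)-Cr\qquad\text{for all }x'.
\end{equation}

\begin{lemma}\label{count}
Let $1\le k\le n$ and $0<\gamma\le1$. There are $O(\gamma^{-2k}r^{k-n})$ cubes $Q$ for which the projection of the convex hull of $\Gamma_Q$ onto some coordinate $k$-plane contains a ball of radius $\gamma$.
\end{lemma}
\begin{proof}
Fix the plane $V$. We may assume that the projections contain a fixed ball $B(\zeta_0,\gamma/2)$, at the cost of a factor $O(\gamma^{-k})$. Let $x,x'$ lie in the union of the corresponding $Q^*$, with $x'-x\in V$. By (\ref{subgrad}),
\[
\phi(x')-\phi(x)\ge\zeta_0\cdot(x'-x)+\tfrac\gamma2|x'-x|-Cr.
\]
Adding the same inequality with $x,x'$ exchanged gives $|x-x'|\lesssim r/\gamma$. By Fubini's theorem the union has measure $O((r/\gamma)^k)$.
\end{proof}

Choose a segment $I_Q$ joining two points of $\Gamma_Q$ at maximal distance. If $|I_Q|\le1/\nu$, we say $Q$ has type I. Otherwise let $\ell_Q$ be the line containing $I_Q$. We say $Q$ has type III if $\Gamma_Q$ lies within $\delta^2$ of $\ell_Q$, and type II if not.

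For type II, $\Gamma_Q$ contains the vertices of a triangle of area $\gtrsim\delta^2/\nu$. Lemma \ref{count} with $k=2$ shows that there are $O(\nu^4\delta^{-8}r^{2-n})$ such cubes. With $k=1$ it shows that the number of cubes of type III is $O(m_0)$, where
\[
m_0=\nu^2r^{1-n}.
\]

For types I and II, put $\phi_Q=\phi_s$, using a mollifier $\varrho\ge0$. For type III, fix $p_Q\in I_Q$, let $\pi_Q$ be the orthogonal projection annihilating the direction of $\ell_Q$, and put
\[
\phi_Q(x)=\phi\big(x-\pi_Q(x-x_Q)\big)+p_Q\cdot\pi_Q(x-x_Q).
\]
This function is convex. On $Q^*$ we have $|\phi-\phi_Q|\lesssim\delta^2r$, and $\nabla\phi_Q$ lies on $\ell_Q$, within $\delta^2$ of $\Gamma_Q$. In all cases set $u_Q=\beta_Qb\,\chi_{\{y\ge\phi_Q(x)\}}$.

\subsection*{The error estimate}
We apply (\ref{sob2}) to $\sum_Q(\beta_Qu-u_Q)$, which gives the bound
\[
N^3\sum_Q\int_{Q'}|\phi-\phi_Q|^2\,dx.
\]
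For type I, $|\phi-\phi_s|\lesssim s/\nu$ on $Q'$. By (\ref{moll}), these cubes contribute $\lesssim N^3s^3/\nu=\nu^{-1/4}$. For type II, $|\phi-\phi_s|\lesssim s$, so each integral is $O(s^3r^{n-1})$ by (\ref{moll}). These cubes contribute $\lesssim\nu^6\delta^{-9}N^{-1}$. Type III contributes $\lesssim N^3\delta^4r^{n+2}m_0=\nu^5\delta$. All three quantities are $O(N^{-c})$.

For types I and II, $u_Q^*$ is negligible on $P$, by (\ref{nonnormal}), Lemma \ref{nonstat} and (\ref{sob1}). It remains to treat the sum $u_{\rm III}$ of the $u_Q$ of type III.

\subsection*{Estimation of the main term}
Let $Q$ have type III. For $p\in2P$ and $\tau\approx N$, we claim that
\begin{equation}\label{packet}
|\widehat u_Q(\tau p,-\tau)|\lesssim N^{-2}r^{n-1},
\end{equation}
and that the left side is negligible if $\dist(p,\ell_Q)\ge\delta$. Indeed,
\[
\widehat u_Q(\tau p,-\tau)=\int e^{i\tau(\phi_Q(x)-p\cdot x)}a(x,\phi_Q(x))\,dx,
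\]
where $a(x,y)=\int_0^\infty(\beta_Qb)(x,y+y')e^{i\tau y'}dy'$ satisfies $|\partial^\alpha a|\lesssim N^{-1}r^{-|\alpha|}$. On lines parallel to $e$, the derivative of the phase is monotone, and has size $\gtrsim N$ by (\ref{nonnormal}). So van der Corput's lemma gives (\ref{packet}). The phase is affine in the directions orthogonal to $\ell_Q$. If $\dist(p,\ell_Q)\ge\delta$, each integration by parts in these directions gains $(Nr\delta)^{-1}=\nu^{-1}$. This proves the claim.

Put $A_Q(p)=p\cdot x_Q-\phi(x_Q)$, and lift $\ell_Q$ to the line
\[
\tilde\ell_Q=\{(p,A_Q(p)):p\in\ell_Q\}\subset\R^d.
\]
On $\supp u_Q$ we have $z\cdot(p,-1)=A_Q(p)+O(r)$. Cover $P$ by grid cubes $\Delta$ of side $\delta$, and tile $\R$ by intervals $J$ of length $\delta$. For each $\Delta$, assign every $Q$ with $\dist(\Delta,\ell_Q)\le\delta$ to one interval $J$ such that $\Delta\times J$ is within $C\delta$ of $\tilde\ell_Q$. The other cubes $Q$ make a negligible contribution on $\Delta$. Let $m(\Delta,J)$ be the number of cubes assigned to $J$, and let $u_{\Delta,J}$ be the sum of their $u_Q$. Only $O(\delta^{-1})$ intervals $J$ occur, and
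\begin{equation}\label{total}
\sum_{\Delta,J}m(\Delta,J)\lesssim m_0/\delta.
\end{equation}

The set $\Omega=\{(\tau p,-\tau):p\in\Delta,\ \tau\approx N\}$ is covered by balls of radius $1/r$ with total volume $O(N^d\delta^n)$. For each ball, take a Schwartz function adapted to it, of modulus at least $1$ there, whose inverse Fourier transform is supported in $B(0,r)$. The products of this function with the $\widehat u_Q$ are almost orthogonal, because the cubes $CQ$ have bounded overlap. Hence, up to negligible terms, (\ref{packet}) gives
\[
\int_\Omega|\widehat u_{\Delta,J}|^2\,d\xi\lesssim N^d\delta^n\cdot N^{-4}r^{2n-2}\,m(\Delta,J).
\]
For $p\in\Delta$, the function $z\cdot(p,-1)$ varies by $O(\delta)$ on $\supp u_{\Delta,J}$. By (\ref{sob1}), the integral of $(u_{\Delta,J}^*)^2$ over $\Delta$ is at most a constant times $\delta N^{d+1-n}$ times this bound. Substituting the value of $r$ and summing in $J$, we obtain, again up to negligible terms,
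\begin{equation}\label{mainterm}
\|u_{\rm III}^*\|_{L^2(\Delta)}\lesssim\nu^{d/2}\delta\,m_0^{-1/2}\sum_Jm(\Delta,J)^{1/2}.
\end{equation}
Cauchy--Schwarz and (\ref{total}) give only $\|u_{\rm III}^*\|_2\lesssim\nu^{d/2}$. The gain comes from the next lemma.

\begin{lemma}\label{lines}
\begin{enumerate}
\item There are $O(\nu^d\delta^{-n})$ pairs with $m(\Delta,J)\ne0$.
\item By Theorem A,
\[
\sum_\Delta\Big(\sum_Jm(\Delta,J)^{1/2}\Big)^2\lesssim\nu^{d+1}\delta^{-2+1/d}m_0.
\]
\end{enumerate}
\end{lemma}

\begin{proof}[Proof that Lemma \ref{lines} implies Proposition \ref{oneprop}]
Part (2) and (\ref{mainterm}) give $\|u_{\rm III}^*\|_2^2\lesssim\nu^{2d+1}\delta^{1/d}$. For $\epsilon$ small this settles $q=2$. Part (1), (\ref{total}), (\ref{mainterm}) and Cauchy--Schwarz give $\|u_{\rm III}^*\|_1\lesssim\nu^d\delta^{1/2}$. Interpolating with $\|u_{\rm III}^*\|_2\lesssim\nu^{d/2}$, we get $\|u_{\rm III}^*\|_q\lesssim\nu^d\delta^{1/q-1/2}$. For $\epsilon$ small this settles $q<2$.
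\end{proof}

\begin{proof}[Proof of Lemma \ref{lines}]
The function $\Phi(p)=\sup_{|x|\le1}(p\cdot x-\phi(x))$ is convex and $1$-Lipschitz. We have $A_Q\le\Phi$ everywhere. By (\ref{subgrad}), $\Phi\le A_Q+\delta/2$ on $I_Q$. So each $\tilde\ell_Q$ contains a segment of length at least $1/\nu$ lying within $\delta/2$ of the graph of $\Phi$.

For (1), let $\mathcal K$ be the epigraph of $\Phi$, intersected with a large fixed box. Let $z_Q$ be the point at height $\delta$ above the midpoint of this segment. The Macbeath region $M(z_Q,1)$ of $\mathcal K$ contains the segment raised by $\delta$, and a ball of radius $\gtrsim\delta$ about $z_Q$. So $M(z_Q,C\nu)$ contains every $\Delta\times J$ to which $Q$ is assigned. Since $\mathcal K$ lies above the graph of $A_Q$, the region $M(z_Q,1)$ lies in the strip $\Phi\le y\le\Phi+2\delta$. A maximal disjoint family of the regions $M(z_Q,\frac12)$ therefore has total volume $O(\delta)$. By Lemma B, its $C'\nu$-fold dilates cover all the $M(z_Q,C\nu)$. Their union has volume $O(\nu^d\delta)$, which proves (1).

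For (2), we use the following consequence of Theorem A; its relation to extending line segments is discussed in \cite{ke}. Let $E$ be a union of grid $\delta$-cubes in a fixed ball of $\R^k$. Consider the lines that pass within $C\delta$ of at least $\eta/\delta$ of these cubes. Their $C\delta$-neighborhoods cover a subset of the ball of measure
\begin{equation}\label{extension}
\lesssim_{\epsilon'}\delta^{-\epsilon'}\eta^{-k}|E|\qquad\text{for every }\epsilon'>0.
\end{equation}
Indeed, after a fixed rescaling, $\mathcal N_{C'\delta}\chi_E\gtrsim\eta$ on that subset.

Let $m(\Delta)=\sum_Jm(\Delta,J)$. For dyadic $\mu$, let $E$ be the union of the cubes with $\mu\le m(\Delta)<2\mu$, and let $\#E$ be their number. There are $O(\log N)$ values of $\mu$, and $\mu\,\#E\lesssim m_0/\delta$ by (\ref{total}). Put $\eta=\delta^{1/d}$. Call $Q$ \emph{rich} if $\ell_Q$ passes within $\delta$ of at least $\eta/\delta$ cubes of $E$. Write $m=m_1+m_2$, where $m_1$ counts the rich cubes. By Cauchy--Schwarz,
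\[
\sum_{\Delta\subset E}\Big(\sum_Jm_2(\Delta,J)^{1/2}\Big)^2\lesssim\delta^{-1}\sum_{\Delta\subset E}\sum_Jm_2(\Delta,J)\lesssim\eta\delta^{-2}m_0.
\]

By (\ref{extension}) in $\R^n$, the segments $I_Q$ of the rich cubes are covered by $O(\delta^{-\epsilon'}\eta^{-n}\#E)$ grid cubes. Above each of these, $O(1)$ cubes $\Delta\times J$ lie within $C\delta$ of the graph of $\Phi$. Every rich $\tilde\ell_Q$ meets $\gtrsim(\nu\delta)^{-1}$ of the cubes $\Delta\times J$ obtained in this way. By (\ref{extension}) in $\R^d$, there are therefore $O(\delta^{-2\epsilon'}\nu^d\eta^{-n}\#E)$ pairs with $m_1(\Delta,J)\ne0$. Hence
\[
\sum_{\Delta\subset E}\Big(\sum_Jm_1(\Delta,J)^{1/2}\Big)^2\lesssim\mu\,\delta^{-2\epsilon'}\nu^d\eta^{-n}\#E\lesssim\delta^{-2\epsilon'}\nu^d\eta^{-n}\delta^{-1}m_0.
\]
Since $\eta\delta^{-2}=\eta^{-n}\delta^{-1}=\delta^{-2+1/d}$, summing in $\mu$ with $\epsilon'$ small proves (2).
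\end{proof}

\begin{remark}\label{three}
When $d=3$, we may use C\'ordoba's estimate \cite{co} in $\R^2$ and Wolff's estimate \cite{wo} in $\R^3$. The latter gives (\ref{extension}) with an extra factor $\delta^{-1/2}$. Taking $\eta=\delta^{1/6}$, we get (2) with $\delta^{-2+1/6}$, which is enough.
\end{remark}

\section{The estimate for regular caps}\label{regular}
It remains to prove Proposition \ref{regprop}. In this section constants may depend on $L$. By (\ref{top}) and (\ref{trivial}), we may assume that $t$ is small and $N$ is large in terms of $L$.

Let $(\omega,t)$ be $L$-regular. The diameter bound gives $D(\omega,t)\lesssim1$. Also $K(\omega,2t)$ contains a cap of depth $t$ of a ball of radius $1/L$. Thus $D\approx1$ and $X_N\approx v_N^q$.

\subsection*{Approximating the boundary}
Cover $\partial K$ by $O(1)$ small closed balls centered on $\partial K$. Fix one, with center $z_0$, and use the chart at $z_0$ with $e_d=-z_0/|z_0|$. Let $F\subset\R^n$ be the projection of the part of $F_L$ in this ball, and put $\dd(x)=\dist(x,F)$. It suffices to consider regular pairs whose cap meets this part of $F_L$. For these, $\omega=(p,-1)/|(p,-1)|$ with $|p|\lesssim1$, and $K(\omega,2t)$ is also a cap of the epigraph of $\phi$.

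The inscribed balls and the Lipschitz bound give a constant $A\lesssim1$ with
\begin{equation}\label{touch}
0\le\phi(x+v)-\phi(x)-\nabla\phi(x)\cdot v\le A|v|^2,\qquad x\in F,\ v\in\R^n.
\end{equation}
Following Lasry and Lions \cite{ll}, define
\[
g(x)=\inf_{x'}\Big(A|x-x'|^2+\sup_v\big(\phi(x'+v)-A|v|^2\big)\Big).
\]
Then $g$ is convex and $g-A|x|^2$ is concave, so $0\le\nabla^2g\le2A$. Also $g\ge\phi$, and $g$ lies below every paraboloid $A|x-x'|^2+\text{const}$ that lies above $\phi$. Put $w=g-\phi$. We claim that
\begin{equation}\label{w}
0\le w\le A\dd^2,\qquad|\nabla w|\le2A\dd\quad\text{a.e.}
\end{equation}
The first bound follows from (\ref{touch}). For the second, note that a subgradient $\zeta$ of $\phi$ at $x$ satisfies $(\zeta-\nabla g(x))\cdot v\le A|v|^2+w(x)$ for all $v$. In particular $\nabla\phi=\nabla g$ on $F$.

For each dyadic $t$, put $r=\sqrt t$, and consider the grid cubes $Q\subset\R^n$ of side $r$ that meet $F$. Fix $x_Q\in Q\cap F$. Let $\Omega_Q$ be the set of $\omega$ such that $(\omega,t)$ is regular and its cap contains a point $(x,\phi(x))$ with $x\in Q\cap F$. Choose $Q^*=B(x_Q,Cr)$ so large that $K(\omega,2t)$ lies over $\frac14Q^*$ for all $\omega\in\Omega_Q$. At such a point $x$, the function $\phi(x)-p\cdot x$ is within $O(t)$ of its minimum. So (\ref{touch}) and the Lipschitz bound for $\nabla g$ give
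\begin{equation}\label{pclose}
|p-\nabla\phi(x_Q)|\lesssim r,\qquad\omega\in\Omega_Q.
\end{equation}

Let $\epsilon>0$ be small, and set $\gamma=N^{-1+\epsilon}$ and $\eta=N^{-4\epsilon}$. We say that $Q$ \emph{has a gap} if $\dd>\eta r$ at some point of $Q^*$.

\subsection*{Cubes with a gap}
If $Q$ has a gap, then $2Q^*$ contains a ball of radius $\eta r/2$ on which $\eta r/2\le\dd\le Cr$. A given point satisfies these inequalities for $O(\log(1/\eta))$ values of $t$. Hence
\[
\sum_t\sum_{Q\text{ with a gap}}r^n\lesssim\eta^{-n}\log(1/\eta)\lesssim\eta^{-d}.
\]
For a regular pair, $U(\omega,t)$ contains the spherical ball of radius $c_1r/L$ about $\omega$. By (\ref{pclose}), $\Omega_Q$ is covered by $O(1)$ such sets. Lemma \ref{rescale} gives $\int_{\Omega_Q}X_N(\omega,t)\,d\omega\lesssim N^{-c}r^n$. So the cubes with a gap contribute $O(N^{-c}\eta^{-d})$. We fix $\epsilon<1/10$ so small that this is $O(N^{-c/2})$.

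\subsection*{Cubes without a gap}
Put $s=\gamma r$. We now use an even mollifier whose second moments vanish. For $Q$ without a gap, change variables by
\[
x=x_Q+r\tilde x,\quad y=\phi(x_Q)+r\nabla\phi(x_Q)\cdot\tilde x+t\tilde y,\quad p=\nabla\phi(x_Q)+r\tilde p.
\]
The graphs of $\phi$ and $\phi_s$ become those of a convex function $f$ and of $f_\gamma$, where $0\le f\le A|\tilde x|^2$. By (\ref{pclose}), $|\tilde p|\lesssim1$. The Jacobian in $z$ is $t^{(d+1)/2}$. Hence $v_N(\omega,t)$ is bounded by a constant times a supremum of expressions
\[
N^{\frac{d+1}2}\Big|\int_{\tilde y\ge f(\tilde x)}b(\tilde z)e^{-i\tau\tilde z\cdot(\tilde p,-1)}\Psi(\tilde z\cdot(\tilde p,-1))\,d\tilde z\Big|.
\]
Here $\tau\approx N$, and $\Psi$ lies in a bounded subset of $C_c^\infty(\R)$. The function $b$ is a fixed smooth cutoff, equal to $1$ on the rescaled caps and supported over the image of $\frac12Q^*$. On the support of $\Psi$, the quantity $\tilde y-\tilde p\cdot\tilde x$ exceeds $\min(f-\tilde p\cdot\tilde x)$ by at least $1/4$.

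We replace $f$ by $f_\gamma$ in this integral. Since $Q$ has no gap, (\ref{w}) gives $|f-f_\gamma|\lesssim\gamma$ and $|\nabla f-\nabla f_\gamma|\lesssim\eta+\gamma$ over $\supp b$. At points of the graph of $f_\gamma$ in the support of the amplitude, $f-\tilde p\cdot\tilde x$ therefore exceeds its minimum by at least $1/8$. The minimum is attained at a bounded distance, so convexity gives $|\nabla f-\tilde p|\gtrsim1$ there. Hence also $|\nabla f_\gamma-\tilde p|\gtrsim1$. By Lemma \ref{nonstat}, the integral with $f_\gamma$ is negligible, uniformly in $t$, $Q$ and $\omega$.

\subsection*{The error estimate}
By (\ref{sob2}), the square of the error, integrated over $\Omega_Q$, is
\[
\lesssim N^3r^{-4}\int_{Q^*}|\phi-\phi_s|^2\,dx.
\]
We bound the supremum over $t$ by the $\ell^2$ sum. By H\"older's inequality, the proposition follows once we show
\begin{equation}\label{square}
\sum_tr^{-4}\int_{\{\dd\le\eta r\}}|\phi-\phi_s|^2\,dx\lesssim\gamma^4+\gamma^3\eta,
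\end{equation}
since $N^3(\gamma^4+\gamma^3\eta)\lesssim N^{-\epsilon}$. All the sets involved lie in a fixed ball. We write $\phi=g-w$ and treat the two terms separately.

After a smooth truncation, $g$ has bounded $H^2$ norm. The moment conditions give $|1-\widehat\varrho(\zeta)|\lesssim\min(|\zeta|^3,1)$. By Plancherel's theorem, $\sum_ts^{-4}\|g-g_s\|_2^2\lesssim1$. So $g$ contributes $O(\gamma^4)$.

For $w$, first consider the set $\{\dd\le2s\}$. By (\ref{w}) and Young's inequality,
\[
\sum_tr^{-4}\int_{\{\dd\le2s\}}|w-w_s|^2\lesssim\gamma^4\sum_ts^{-4}\int_{\{\dd\le3s\}}\dd^4\,dx\lesssim\gamma^4.
\]
On $\{2s<\dd\le\eta r\}$, (\ref{w}) gives $|w-w_s|\lesssim s\dd$. We apply (\ref{moll}) with $W$ equal to $\dd$ on this set and zero elsewhere. The contribution is
\[
\lesssim\sum_tr^{-4}s^3\int_{\{0<\dd\le2\eta r\}}\dd\,d|\nabla^2w|
=\gamma^3\int_{\{\dd>0\}}\sum_{t:\,r\ge\dd/(2\eta)}\frac\dd r\,d|\nabla^2w|\lesssim\gamma^3\eta,
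\]
because $\nabla^2w$ has bounded mass on bounded sets. This proves (\ref{square}) and Proposition \ref{regprop}, and with it Theorems \ref{weak} and \ref{strong}. \qed

\end{document}
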